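# Superconformal algebras from Killing spinors and generalized Ricci-flat metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Álvarez-Cónsul, De Arriba de La Hera and Garcia-Fernandez attached an $N=2$ superconformal algebra in the chiral de Rham complex to each solution of the twisted Hull–Strominger system. We remove their hypothesis that the Lee form is closed, enlarge the algebra to Odake's, and prove a converse. We prove the same equivalence for the structure groups $Sp(n)$, $G_2$ and $Spin(7)$. This gives the $G_2$ algebra conjectured by De Arriba de La Hera, Galdeano and Garcia-Fernandez, and two commuting Shatashvili–Vafa algebras on every $Spin(7)$-manifold. The main tool is a theorem on general Courant algebroids: the supercurrent of a generalized metric generates an $N=1$ algebra exactly when the generalized Ricci tensor vanishes.

## 1. Introduction

Let $(M,g)$ be a connected Riemannian $m$-manifold. Let $P\to M$ be a principal bundle whose Lie algebra has an invariant nondegenerate form $\langle\,,\rangle$. Fix a connection on $P$, with curvature $F$, and a three-form $H$ with
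$$dH=\langle F\wedge F\rangle .$$
These data define a string Courant algebroid $E=TM\oplus\operatorname{ad}P\oplus T^*M$. Let $\Omega$ be the chiral de Rham complex of $E\otimes\mathbb C$. It is a sheaf of vertex superalgebras with an odd derivation $S$ whose square is the translation operator $T$. Put $\nabla^+=\nabla^g+\frac12g^{-1}H$.

Let $K\subset SO(m)$ be $SU(n)$, $Sp(n)$, $G_2$ or $Spin(7)$, with Lie algebra $\mathfrak k\subset\Lambda^2$. Call a $K$-structure on $(M,g)$ **supersymmetric** if:

* **(K1)** $\nabla^+$ preserves it, and $F$ is a section of $\mathfrak k\otimes\operatorname{ad}P$;
* **(K2)** for $K=SU(n)$ or $Sp(n)$, all its associated almost complex structures are integrable.

These are the geometric form of the heterotic Killing spinor equations, with no condition on the dilaton one-form. A solution of the twisted Hull–Strominger system is a supersymmetric $SU(n)$-structure with closed Lee form, where $H=-d^c\omega$ [AAG, §2].

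### Previous results

* Each solution of the twisted Hull–Strominger system gives an $N=2$ algebra with $c=3n$ [AAG, Theorem 1.1]. A second theorem in [AAG] treats coupled Hermitian–Einstein metrics when there is a holomorphic volume form. It allows $\Lambda_\omega F\ne0$, a case we do not treat.
* Two commuting $N=2$ algebras exist on Calabi–Yau and generalized Calabi–Yau metric manifolds, and two commuting $N=4$ algebras exist on hyperkähler manifolds [H1, HZ]. An $N=4$ algebra exists on homogeneous Hopf surfaces [AAG0].
* Two commuting Odake algebras exist on Calabi–Yau threefolds [EHKZ]. Two commuting Shatashvili–Vafa algebras exist for holonomy $G_2$ [RD]. The $Spin(7)$ case is left open in [RD]. See also the survey [H2].
* Conjecture 1.1 of [DGG] predicts the deformed Shatashvili–Vafa algebra $SV_a$ for supersymmetric $G_2$-structures with $dH=0$. Its authors expect the same with a gauge bundle. They verify the conjecture for five homogeneous families on $S^3\times T^4$ and $S^3\times S^3\times S^1$.

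### New results

We say that sections of $\Omega$ *realize* an algebra if they satisfy its defining brackets and relations, with superpartners given by $S$. This is what the proofs of the embedding theorems in [AAG] and [RD] verify. For $N=2$ with $c=3n$ the resulting homomorphism is injective, since the universal algebra is simple [GK]. We make no injectivity claim for the extended algebras.

An odd section $G$ is a *Neveu–Schwarz (NS) vector* if $G$ and $L=\frac12SG$ realize the $N=1$ algebra.

| $K$ | $m$ | sections | algebra | $c$ |
|---|---|---|---|---|
| $SU(n)$ | $2n$ | $J,X^+,X^-$ | Odake's extension of $N=2$ | $3n$ |
| $Sp(n)$ | $4n$ | $J^1,J^2,J^3$ | small $N=4$ | $6n$ |
| $G_2$ | $7$ | $\Phi,X$ | $SV_a$ | $\frac{21}2+3a^2$ |
| $Spin(7)$ | $8$ | $X$ | Shatashvili–Vafa $Spin(7)$ | $12$ |

**Theorem A.** *Every $K$-structure on $(M,g)$ defines the global sections of $\Omega$ listed in the table (see §4.1).*

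1. *These sections, together with some NS vector, realize the listed algebra if and only if the structure is supersymmetric. For $SU(n)$, the $N=2$ relations for $J$ alone already force supersymmetry. For $G_2$, with three-form $\varphi$, the parameter is $a=-\frac1{6\sqrt2}H_{ijk}\varphi_{ijk}$, which is automatically constant.*
2. *If the structure is supersymmetric and its Lee form is closed, there is a second NS vector commuting with the whole algebra.*

On the solutions considered in [AAG], our $N=2$ algebra is theirs (Remark 8). In the conventions of [DGG] we have $a=-\frac7{6\sqrt2}\tau_0$, which is $-\sqrt2$ times their Dirac eigenvalue. So Theorem A proves their conjecture, in the sense above, and its extension to gauge bundles.

**Theorem B.** *Let $E$ be any Courant algebroid over a connected manifold $M$, with anchor $\pi$ and a divergence $\operatorname{div}$. Let $E=V_+\oplus V_-$ be an orthogonal decomposition with $\pi(V_-)=TM$. There are canonical odd global sections $G_\pm$ of the chiral de Rham complex of $E\otimes\mathbb C$ with the following properties.*

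1. *$G_+$ is an NS vector if and only if the generalized Ricci tensor of $(V_+,\operatorname{div})$ vanishes. Its central charge is then $\frac32\operatorname{rk}V_+-3\mathcal R$, where $\mathcal R$ is the generalized scalar curvature.*
2. *If in addition $\pi(V_+)=TM$ and $\operatorname{div}$ is compatible with $V_+$, then $G_-$ is an NS vector commuting with $G_+$.*

**Corollary C.** *The chiral de Rham complex of any Ricci-flat Riemannian $m$-manifold has two commuting NS vectors of central charge $3m/2$. If the holonomy lies in $K$, they extend to two commuting realizations of the algebra in the table, with $a=0$. This includes $K=Spin(7)$.*

**Sources of the method.** We split off free fermions as in [GS] and use a supercurrent of Kac–Todorov type [KT]. The coset $\mathfrak{so}(m)_1/\mathfrak k_1$, and the role of $G$ as a primary field for it, come from the physical analysis of [ShV]. The connection in §4.2 follows the idea of generalized special holonomy [CSW]. Along the way we recover the known fact that Killing spinors imply generalized Ricci-flatness [GF].

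## 2. Splitting off the fermions

We write $xy=x_{(-1)}y$, nest products from the right, and sum over repeated indices. Two elements *commute* if their $\lambda$-bracket is zero. We use skew-symmetry, quasi-commutativity and the commutator formula [K]:
$$[x_\lambda y]=-(-1)^{|x||y|}[y_{-\lambda-T}x],\qquad xy-(-1)^{|x||y|}yx=\int_{-T}^0[x_\lambda y]\,d\lambda,$$
$$[x_{(p)},y_{(q)}]=\sum_{j\ge0}\binom pj(x_{(j)}y)_{(p+q-j)} .$$

Let $E$ be a Courant algebroid, complexified from now on. We normalize the pairing so that $[s,s']+[s',s]=D(s,s')$, where $(Df,s)=\pi(s)f$. For string algebroids we use twice the pairing of [AAG].

By [H1] (see also [AAG, Proposition 4.4]), $\Omega$ contains the smooth functions and an odd copy $\psi(E)$ of the sections of $E$. The normally ordered product of functions is their usual product, and $\Omega$ is universal subject to
$$\begin{gathered}\psi(fs)=f\psi(s),\qquad Sf=\psi(Df),\qquad [f_\lambda f']=[f_\lambda\psi(s)]=0,\\ [\psi(s)_\lambda\psi(s')]=(s,s'),\qquad [S\psi(s)_\lambda f]=\pi(s)f,\\ [S\psi(s)_\lambda\psi(s')]=\psi([s,s']),\qquad [S\psi(s)_\lambda S\psi(s')]=S\psi([s,s'])+\lambda(s,s').\end{gathered}\tag{1}$$

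Each stalk is therefore spanned by products of derivatives of the elements $f,\psi(s),S\psi(s)$. Give these the weights $0,\frac12,1$. The relations are homogeneous, so the stalks are graded by $\frac12\mathbb Z_{\ge0}$. Weight $0$ consists of the functions, and weight $\frac12$ is $\psi(E)$. We check all identities on stalks.

Let $E=V_+\oplus V_-$ be an orthogonal decomposition, with $m=\operatorname{rk}V_+$. Choose a local orthonormal frame $e_A$ consisting of a frame $e_i$ of $V_+$ and a frame $e_\alpha$ of $V_-$. Put
$$\psi_A=\psi(e_A),\qquad\partial_A=\pi(e_A),\qquad c_{ABC}=([e_A,e_B],e_C).$$
The functions $c_{ABC}$ are totally skew. For a skew matrix of functions $\xi$, put $\hat\xi=\frac12\xi_{AB}\psi_A\psi_B$. Then
$$[\hat\xi_\lambda\psi_A]=-\xi_{AB}\psi_B.\tag{2}$$
By (1) and (2), the elements
$$P_A=S\psi_A+\tfrac12c_{ABC}\psi_B\psi_C$$
commute with every $\psi_B$.

Let $\mathcal D$ be the subalgebra generated by the functions and the $P_A$. It is purely even. Let $\mathcal F_E$ be the free fermion algebra generated by the $\psi_A$. Multiplication maps $\mathcal D\otimes\mathcal F_E$ onto the stalk. It is injective, because fermionic annihilation operators take any nonzero element of $\mathcal D\otimes\mathcal F_E$ to a nonzero element of $\mathcal D\otimes1$. So the stalk is $\mathcal D\otimes\mathcal F_E$, and $\mathcal D$ is the commutant of $\mathcal F_E$.

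Define a *bidegree* in $(\mathbb Z/2)^2$ by giving $\mathcal D$, $\psi_i$, $\psi_\alpha$ the bidegrees $(0,0)$, $(1,0)$, $(0,1)$.

**Lemma 1.**

(a) *The bidegree does not depend on the frame.*

(b) *Let $x$ be odd, or homogeneous of nonzero bidegree. If $x$ commutes with all $\psi_A$, or if $Tx=0$, then $x=0$.*

(c) *An odd derivation that kills all $\psi_A$ is zero.*

*Proof.* (a) Take a second frame $e'_A$. Functions and the $\psi'_A$ have the same bidegree in both gradings. In the first grading, the $(1,1)$-component of $P'_A$ has weight one, so it equals $r_{i\alpha}\psi_i\psi_\alpha$ for some functions $r_{i\alpha}$. It commutes with every $\psi'_\beta$, because $P'_A$ does and $\psi'_\beta$ is homogeneous. Hence $r=0$, and the two gradings agree on generators.

(b) The commutant $\mathcal D$ is even and has bidegree $(0,0)$. If $Tx=0$, then $\lambda[x_\lambda\psi_A]=0$, so $x\in\mathcal D$.

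(c) The derivation preserves the commutant $\mathcal D$. Since it is odd and $\mathcal D$ is even, it kills $\mathcal D$. ∎

**Lemma 2.** *Let $A,B$ range over any subset of the indices. Suppose $u$ is even and $[u_\lambda\psi_A]=\lambda\rho_{AB}\psi_B$ for functions $\rho_{AB}$. Then $\rho$ is skew, and $u-T\hat\rho$ commutes with these $\psi_A$.*

*Proof.* Applying $u_{(1)}$ to $\psi_{A(0)}\psi_B=\delta_{AB}$ gives $\rho_{AB}+\rho_{BA}=0$. Now use (2). ∎

## 3. Proof of Theorem B

A divergence is a linear map $\operatorname{div}:\Gamma(E)\to C^\infty(M)$ with $\operatorname{div}(fs)=f\operatorname{div}s+\pi(s)f$. Put $d_A=\operatorname{div}e_A$. We use the curvatures of Ševera and Valach [ŠV, §§3–4]. For $s\in\Gamma(V_+)$ and $b\in\Gamma(V_-)$,
$$\operatorname{Ric}(s,b)=\operatorname{div}[b,s]_+-\pi(b)\operatorname{div}s-\operatorname{tr}_{V_+}[[\,\cdot\,,b]_-,s]_+ .$$
In our frame,
$$\begin{aligned}\operatorname{Ric}_{i\alpha}&=\partial_jc_{ij\alpha}+d_jc_{ij\alpha}-\partial_\alpha d_i+c_{ij\beta}c_{j\beta\alpha},\\ \mathcal R&=d_id_i+2\partial_id_i-\tfrac16c_{ijk}c_{ijk}-\tfrac12c_{ij\alpha}c_{ij\alpha}.\end{aligned}\tag{3}$$
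The Ricci tensor of $V_-$, evaluated on $(b,s)$, differs from $\operatorname{Ric}(s,b)$ by
$$\operatorname{div}[s,b]-\pi(s)\operatorname{div}b+\pi(b)\operatorname{div}s .$$
The divergence is *compatible* if this expression vanishes. This holds whenever $\operatorname{div}$ is locally the divergence of a density [ŠV, §2].

Define locally
$$\mathbb G=P_A\psi_A-\tfrac16c_{ABC}\psi_A\psi_B\psi_C-T(d_A\psi_A).$$
Then $[\psi_{A\,\lambda}\mathbb G]=S\psi_A-(\lambda+T)d_A$, so $[\mathbb G_\lambda\psi_A]=S\psi_A+\lambda d_A$. Lemma 1(c) gives $\mathbb G_{(0)}=S$. The commutator formula gives $\mathbb G_{(1)}(\psi_Af)=\partial_Af+d_Af$. Hence
$$[\mathbb G_\lambda\psi(s)]=S\psi(s)+\lambda\operatorname{div}s\tag{4}$$
for every section $s$. By Lemma 1(b), equation (4) determines the odd section $\mathbb G$. So $\mathbb G$ is global.

Let $G_+$ and $G_-$ be its components of bidegree $(1,0)$ and $(0,1)$. They are global by Lemma 1(a). Explicitly,
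$$G_+=Q_i\psi_i-\tfrac16c_{ijk}\psi_i\psi_j\psi_k-T(d_i\psi_i),\qquad Q_i=P_i-\tfrac12c_{i\alpha\beta}\psi_\alpha\psi_\beta.\tag{5}$$
Exchanging Latin and Greek indices gives $G_-$.

Put $S_\pm=G_{\pm(0)}$. Splitting $S^2=T$ by bidegree gives
$$S_+S_-+S_-S_+=0,\qquad S_+^2+S_-^2=T.\tag{6}$$

**Proposition 3.** *For every $(V_+,\operatorname{div})$,*
$$S_-G_+=-T(\operatorname{Ric}_{i\alpha}\psi_i\psi_\alpha),\qquad G_{+(2)}G_+=m-2\mathcal R .$$

*Proof.* The element $u=S_-G_+$ has weight $2$ and bidegree $(1,1)$. Its modes are $u_{(p)}=S_-G_{+(p)}+G_{+(p)}S_-$. So $u_{(0)}=0$ by (6), and
$$u_{(1)}\psi_i=S_-d_i+G_{+(1)}S_-\psi_i .$$
Taking components in (1) and in the definition of $P_i$ gives
$$S_-f=(\partial_\alpha f)\psi_\alpha,\qquad S_-\psi_i=-\psi_j\,\psi(c_{ij\beta}e_\beta).$$
For $b\in\Gamma(V_-)$ we have $G_{+(1)}\psi(b)=0$ by bidegree. The commutator formula then gives
$$G_{+(1)}(\psi_j\psi(b))=(S_+\psi_j)_{(0)}\psi(b)+d_j\psi(b)=\psi([e_j,b]_-+d_jb).$$
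Therefore
$$u_{(1)}\psi_i=(\partial_\alpha d_i-\partial_jc_{ij\alpha}-c_{ij\beta}c_{j\beta\alpha}-d_jc_{ij\alpha})\psi_\alpha=-\operatorname{Ric}_{i\alpha}\psi_\alpha .$$
By weight, Lemma 2 applies to $u$. By bidegree, $\rho$ has only mixed entries. So $u+T(\operatorname{Ric}_{i\alpha}\psi_i\psi_\alpha)$ commutes with all $\psi_A$, and it vanishes by Lemma 1(b).

For the second formula, write $G_+=G^0-Tx$ with $x=d_i\psi_i$. Here $G^0$ is the section (5) for the local divergence with all $d_A=0$. The $(2)$-product is symmetric on odd elements $y$ of weight $\frac32$, and $y_{(2)}Tx=2y_{(1)}x$. So (4) gives
$$G_{+(2)}G_+=G^0_{(2)}G^0-4\partial_id_i-2d_id_i .$$
The $Q_i$ commute with the $\psi_j$. Also
$$(\psi_1\psi_2)_{(1)}(\psi_1\psi_2)=(\psi_1\psi_2\psi_3)_{(2)}(\psi_1\psi_2\psi_3)=-1,$$
and only complete contractions of the $\psi_j$ contribute in weight zero. Thus
$$G^0_{(2)}G^0=Q_{i(1)}Q_i-\tfrac16c_{ijk}c_{ijk}.$$
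Similarly, from $S\psi_i=Q_i-\frac12c_{ijk}\psi_j\psi_k-c_{ij\alpha}\psi_j\psi_\alpha$ and (1),
$$m=(S\psi_i)_{(1)}S\psi_i=Q_{i(1)}Q_i-\tfrac12c_{ijk}c_{ijk}-c_{ij\alpha}c_{ij\alpha}.$$
Eliminate $Q_{i(1)}Q_i$ and compare with (3). ∎

Let $\mathcal W=\ker S_-$. It is a vertex subalgebra, it is $S$-stable by (6), and $S=G_{+(0)}$ on it. If $\pi(V_-)=TM$, the functions in $\mathcal W$ are constant.

*Proof of Theorem B.* (1) If $G_+$ is an NS vector, then $G_{+(0)}G_+=SG_+$, so $S_-G_+=0$. Proposition 3 and Lemma 1(b) give $\operatorname{Ric}=0$.

Conversely, suppose $\operatorname{Ric}=0$. Then $G=G_+$ lies in $\mathcal W$, so $c=\frac32G_{(2)}G=\frac32m-3\mathcal R$ is constant. Skew-symmetry gives $G_{(1)}G=0$. With $L=\frac12SG$ we obtain
$$[G_\lambda G]=2L+\tfrac c3\lambda^2.\tag{7}$$
Since $L_{(0)}=S_+^2$, we can write $[L_\lambda G]=TG+\lambda x_1+\lambda^2x_2$. Applying $S$ to (7) gives $[L_\lambda G]-[G_\lambda L]=\frac12TG$, that is,
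$$2TG-Tx_1+\big(\lambda^2+(\lambda+T)^2\big)x_2=\tfrac12TG .$$
So $x_2=0$, and $x_1=\frac32G$ by Lemma 1(b). Applying $S$ to $[L_\lambda G]=(T+\frac32\lambda)G$ gives $[L_\lambda L]=(T+2\lambda)L+\frac c{12}\lambda^3$.

(2) By compatibility the Ricci tensor of $V_-$ also vanishes. So $G_-$ is an NS vector, and $G_{+(0)}G_-=G_{-(0)}G_+=0$. The product $G_{-(2)}G_+$ is a function of bidegree $(1,1)$, hence zero. Skew-symmetry now gives $T(G_{-(1)}G_+)=0$, and Lemma 1(b) finishes the proof. ∎

## 4. $K$-structures

We return to the string algebroid of §1. Its pairing and bracket are [AAG, Example 3.2]
$$(Y+r+\xi,\,Z+t+\eta)=\xi(Z)+\eta(Y)+2\langle r,t\rangle,$$
$$\begin{aligned}[Y+r+\xi,\,Z+t+\eta]={}&[Y,Z]-F(Y,Z)+d^P_Yt-d^P_Zr-[r,t]+L_Y\eta-\iota_Zd\xi\\&+\iota_Z\iota_YH+2\langle d^Pr,t\rangle+2\langle\iota_YF,t\rangle-2\langle\iota_ZF,r\rangle ,\end{aligned}$$
where $d^P$ is the covariant derivative on $\operatorname{ad}P$. Take $V_+=\{Y+gY\}$ and $V_-=\{Y-gY+r\}$. A local $K$-frame $E_i$ of $TM$ gives the orthonormal frame $e_i=(E_i+gE_i)/\sqrt2$ of $V_+$.

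### 4.1 The coset algebra

Let $\mathcal F$ be the free fermion algebra on $\psi_1,\dots,\psi_m$, with its Virasoro vector $L^{\mathcal F}$ and its positive definite invariant Hermitian form. Let $\mathcal C\subset\mathcal F$ be the commutant of the currents $\hat\xi$, $\xi\in\mathfrak k$. These currents have level one in all four cases.

We recall the coset construction [GKO]. Subtracting the Sugawara vector of $\mathfrak k$ gives a Virasoro vector $\nu=L^{\mathcal F}-L^{\mathfrak k}\in\mathcal C$, and $L^{\mathfrak k}$ commutes with $\mathcal C$. The modes $\ell_p=\nu_{(p+1)}$ satisfy $\ell_p^\dagger=\ell_{-p}$. By the Sugawara formulas, each $\psi_i$ is $\nu$-primary of weight $h$, and $\nu$ has central charge $mh$, where
$$h=\frac1{2n},\quad\frac3{4(n+2)},\quad\frac1{10},\quad\frac1{16}\qquad\text{for }K=SU(n),\ Sp(n),\ G_2,\ Spin(7).$$
The operator $\ell_1$ kills the weight-one space $\mathcal F_1=\Lambda^2$, because its adjoint kills the vacuum.

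The sections in Theorem A are the following elements of $\mathcal C$.

* For $SU(n)$, put $\chi_j=(\psi_{2j-1}-\mathrm i\psi_{2j})/\sqrt2$ and $\bar\chi_j=(\psi_{2j-1}+\mathrm i\psi_{2j})/\sqrt2$. Then $J=\chi_j\bar\chi_j$, $X^+=\chi_1\cdots\chi_n$ and $X^-=\bar\chi_n\cdots\bar\chi_1$.
* For $Sp(n)$, with complex structures $I_1,I_2,I_3=I_1I_2$, let $J^p\in\mathcal F_1$ be the current whose zero mode acts on the span of the $\psi_i$ as $\mathrm iI_p$.
* For $G_2$, put $\Phi=\frac16\varphi_{ijk}\psi_i\psi_j\psi_k$ and $X=-5\nu$. Here $\Phi\in\mathcal C$ because $\varphi$ is invariant and $\xi_{ij}\varphi_{ijk}=0$ for $\xi\in\mathfrak g_2$.
* For $Spin(7)$, put $X=8\nu$.

For $G_2$, the vector $\Phi$ is $\nu$-primary of weight $\frac32$, and $\Phi_{(p)}\psi_i=0$ for $p\ge1$. Moreover
$$[\Phi_\lambda\Phi]=6X-\tfrac72\lambda^2,\tag{8}$$
as in [ShV]. To see this, note that $\Phi_{(2)}\Phi=-7$. The $G_2$-invariants in $\mathcal F_2=\Lambda^4\oplus(\mathbb C^7)^{\otimes2}$ are spanned by $\nu$ and $L^{\mathfrak k}$, so $\mathcal C_2=\mathbb C\nu$. Comparing $\ell_2(\Phi_{(0)}\Phi)=-\frac{21}2$ with $\ell_2\nu=\frac7{20}$ gives $\Phi_{(0)}\Phi=-30\nu$.

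**Lemma 4.** *The map $\mathcal C\to\Omega$ defined by a local $K$-frame does not depend on the frame. So any $K$-structure embeds $\mathcal C$ in $\Gamma(M,\Omega)$.*

*Proof.* Let $R$ be the vertex subalgebra generated by the functions. It is a commutative ring with derivation $T$. Let $e'_j=\gamma_{ij}e_i$, where $\gamma$ is a $K$-valued function. On $R\otimes\mathcal F$ we have $\psi'_j(z)=\gamma_{ij}(z)\psi_i(z)$, with $\gamma(z)=e^{zT}\gamma$. Since $e^{zT}$ is a ring homomorphism, $\gamma(z)\in K_{\mathbb C}(R[[z]])$.

Substitutions of this form preserve the Clifford relations and the span of the annihilation operators. They therefore define an action of $K_{\mathbb C}(R[[z]])$ on $R\otimes\mathcal F$ fixing the vacuum. An element $x\in\mathcal F$, written in the primed fermions, is $\gamma(z)\cdot x$.

On vectors of bounded weight this action comes from an algebraic representation of a jet group $K_{\mathbb C}(\mathbb C[z]/z^N)$. That group is connected, and its Lie algebra acts by the operators $\hat\xi_{(p)}$ with $\xi\in\mathfrak k_{\mathbb C}$ and $p\ge0$. So each $x\in\mathcal C$ is fixed by the group, and hence by its $R$-points. ∎

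### 4.2 The supercurrent of a supersymmetric structure

Put $\Gamma^+_{ijk}=g(\nabla^+_{E_i}E_j,E_k)$, and let $\mathfrak S$ denote the cyclic sum. Writing the Courant bracket in terms of the Levi-Civita connection gives
$$([Y-gY+r,e_j],e_k)=g(\nabla^+_YE_j,E_k)-\langle F(E_j,E_k),r\rangle,\tag{9}$$
$$\sqrt2\,c_{ijk}=\mathfrak S\Gamma^+_{ijk}-H_{ijk}.\tag{10}$$
By (9), condition (K1) holds exactly when every matrix $c_\alpha=(c_{\alpha jk})$ lies in $\mathfrak k_{\mathbb C}$.

Suppose $\nabla^+$ preserves an orthogonal almost complex structure. For vector fields of type $(1,0)$ we then have $g([Y,Z],W)=-H(Y,Z,W)$. So, given (K1), condition (K2) says that $H^{3,0}=0$ for each associated almost complex structure.

**Lemma 5.** *For a supersymmetric structure, $H=\mathfrak S\beta+\sqrt2\,\mu\varphi$, where $\beta$ is a section of $T^*M\otimes\mathfrak k$ and $\mu$ is a function. The last term occurs only for $G_2$; in the other cases we set $\mu=0$.*

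*Proof.* The orthogonal complement of $\mathfrak S(\mathbb R^m\otimes\mathfrak k)$ in $\Lambda^3$ consists of the forms $\sigma$ with $\iota_y\sigma\in\mathfrak k^\perp$ for all $y$.

For $Spin(7)$, every nonzero element of $\mathfrak k^\perp=\Lambda^2_7$ is nondegenerate, while $\iota_y\sigma$ is degenerate. So $\sigma=0$.

For $G_2$, we have $\iota_y\sigma=\iota_{By}\varphi$ for a linear map $B$. Contracting with $y$ gives $By\times y=0$ for all $y$. So $B$ is scalar and $\sigma\in\mathbb R\varphi$.

For $SU(n)$, the complexified complement is $U(n)$-invariant, so it splits by type. If $\sigma$ has type $(2,1)$ and $y$ has type $(1,0)$, then $\iota_y\sigma$ is a multiple of $\omega$. Contracting with $y$ shows that the multiple is zero. So the complement contains only forms of type $(3,0)+(0,3)$, and $H$ is orthogonal to these.

For $Sp(n)$, write $\mathbb C^m=U\otimes\mathbb C^2$. Then $\mathfrak k_{\mathbb C}=S^2U\otimes\Lambda^2\mathbb C^2$ and
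$$\Lambda^3=(\Lambda^3U\otimes S^3\mathbb C^2)\oplus(S^{(2,1)}U\otimes\mathbb C^2).$$
The map $\mathfrak S$ on $\mathbb C^m\otimes\mathfrak k_{\mathbb C}$ is nonzero and $GL(U)\times SL_2$-equivariant. So its image is the second summand. The first summand is spanned by the $(3,0)$-forms of the various complex structures, so $H$ has no component in it. ∎

Choose $\beta$ using a fixed $K$-equivariant right inverse of $\mathfrak S$ on its image. The connection $\nabla=\nabla^+-\beta$ preserves the $K$-structure. Define
$$\operatorname{div}s=\operatorname{tr}\nabla\pi(s)=\operatorname{div}_g\pi(s)-\theta(\pi s),\qquad\theta(Y)=\beta(E_j,Y,E_j).\tag{11}$$

For $SU(n)$ and $Sp(n)$, each $\beta(Y,\cdot,\cdot)$ is a primitive $(1,1)$-form for the complex structure $I$. Expanding $H=\mathfrak S\beta$ then gives $\theta(Y)=-\frac12H(IY,E_j,IE_j)$, which is the Lee form. For $G_2$ and $Spin(7)$, the Lee form is the vector component of $H$, up to normalization. So $\theta$ is a constant multiple of it, by Schur's lemma.

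Put $w_{ijk}=g(\nabla_{E_i}E_j,E_k)/\sqrt2$, and let $w_i$ be the matrix $(w_{ijk})$. Equations (9)–(11) give
$$c_\alpha,\ w_i\in\mathfrak k_{\mathbb C},\qquad c_{ijk}=\mathfrak Sw_{ijk}-\mu\varphi_{ijk},\qquad d_j=w_{iji}.\tag{12}$$
The rest of §4 and all the bracket computations in §5 use only (12) and $\pi(V_-)=TM$.

By quasi-commutativity and (2),
$$\hat w_i\psi_i=\tfrac12w_{ijk}\psi_i\psi_j\psi_k+T(d_j\psi_j).$$
So (5) becomes
$$G:=G_+=v+\mu\Phi,\qquad v=(Q_i-\hat w_i)_{(-1)}\psi_i .\tag{13}$$
The elements $Q_i-\hat w_i$ commute with $\mathcal C$, so their modes commute with all modes of $\mathcal C$. This has the following consequence.

**Transfer principle.** *If a polynomial in modes of elements of $\mathcal C$ kills every $\psi_i\in\mathcal F$, then it kills $v$.*

**Proposition 6.** *The section $G_-$ commutes with $\mathcal C$, the function $\mu$ is constant, and $G$ is an NS vector.*

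*Proof.* Up to terms commuting with all of $\mathcal F$, the section $G_-$ equals $-\psi_\alpha\hat c_\alpha$. It therefore commutes with $\mathcal C$, by (12). In particular $\mathcal C\subset\mathcal W$.

By transfer, $v$ is $\nu$-primary of weight $h$. Also $\mu\Phi$ is $\nu$-primary of weight $\frac32$. Skew-symmetry gives
$$S\nu=G_{(0)}\nu=-\ell_{-1}G+T\ell_0G.\tag{14}$$
Since $[\ell_1,\ell_{-1}]=[\ell_1,T]=2\ell_0$, we get
$$\ell_1S\nu=2\ell_0(\ell_0-1)G=2h(h-1)v+\tfrac32\mu\Phi.\tag{15}$$
The left side lies in $\mathcal W$, which is $\ell_0$-stable, and $0<h<1$. So both $v$ and $\mu\Phi$ lie in $\mathcal W$. Then $\Phi_{(2)}(\mu\Phi)=-7\mu$ lies in $\mathcal W$ and is constant.

Finally $S_-G=0$, so $\operatorname{Ric}=0$ by Proposition 3 and Lemma 1(b). Theorem B applies. ∎

Put $a=-7\mu$. Since $H_{ijk}\varphi_{ijk}=42\sqrt2\,\mu$, this is the value stated in Theorem A.

**Proposition 7.** *The section $L-\nu$ commutes with $\mathcal C$, and $G$ has central charge $c=\frac32m+3a^2$.*

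*Proof.* Let $y=\ell_0G=hG+(\frac32-h)\mu\Phi$. By (7), (8), transfer and skew-symmetry,
$$y_{(1)}G=G_{(1)}y=0,\qquad y_{(2)}G=G_{(2)}y=\kappa:=\tfrac23hc-7(\tfrac32-h)\mu^2 .$$
The commutator formula reads
$$[\ell_p,G_{(q)}]=(\ell_{-1}G)_{(p+q+1)}+(p+1)y_{(p+q)}.$$
Applying $\ell_0$ to the constants $G_{(1)}G$ and $G_{(2)}G$ gives $(\ell_{-1}G)_{(2)}G=0$ and $(\ell_{-1}G)_{(3)}G=-2\kappa$. Applying $\ell_1$ and $\ell_2$ to $2L=G_{(0)}G$ then gives
$$\ell_1L=0,\qquad2\ell_2L=\kappa.\tag{16}$$

Let $L_-=\frac12G_{-(0)}G_-$, which commutes with $\mathcal C$ by Proposition 6. By (6), the zero mode of $L+L_--L^{\mathcal F}$ kills each $\psi_i$. By weight and bidegree, Lemma 2 applies to this element with Latin indices. So there is a skew matrix of functions $\rho_{ij}$ such that
$$L=\nu+T\hat\rho+(\text{an element commuting with }\mathcal C).$$
Now (16) gives $0=\ell_1L=2\ell_0\hat\rho$. Thus $\hat\rho$ is a combination, with function coefficients, of vectors $x\in\mathcal F_1$ with $\ell_0x=0$.

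For such an $x$ we have $\|\ell_{-1}x\|^2=2\langle x,\ell_0x\rangle=0$. For $x'\in\mathcal C$ we have $\ell_{-1}x'=Tx'$. Hence $\partial_z\,x'(z)x=\ell_{-1}x'(z)x$, which forces $x'(z)x$ to have no pole. So $\hat\rho$ commutes with $\mathcal C$, and so does $L-\nu$.

It follows that $\kappa=2\ell_2\nu=mh$. If $\mu=0$, this gives $c=\frac32m$. For $G_2$ it gives $c=\frac{21}2+147\mu^2=\frac{21}2+3a^2$. ∎

## 5. The brackets

We now prove the "if" part of Theorem A(1). Since $S$ is a derivation,
$$[Sx_\lambda y]=S[x_\lambda y]-(-1)^{|x|}[x_\lambda Sy].\tag{17}$$
So $[x_\lambda y]$ and $[x_\lambda Sy]$ determine all brackets between $\{x,Sx\}$ and $\{y,Sy\}$.

Brackets inside $\mathcal C$ are free fermion brackets. For $x\in\mathcal C$, Proposition 7 gives $[L_\lambda x]=[\nu_\lambda x]$, and Proposition 6 gives $Sx=G_{(0)}x$. The remaining brackets follow from the transfer principle.

### 5.1 The case $SU(n)$

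Here $G=v$ and $[J_\lambda J]=n\lambda$. On the $\psi_i$ we have $J_{(0)}^2=1$ and $J_{(p)}=0$ for $p>0$. By transfer, $G=G^++G^-$ with $[J_\lambda G^\pm]=\pm G^\pm$. Therefore
$$[G_\lambda J]=SJ=G^--G^+,\qquad[J_\lambda SJ]=-G,\qquad[L_\lambda J]=(T+\lambda)J.\tag{18}$$
These are the $N=2$ relations with $c=3n$.

Put $\mathcal E_\pm(z)=\exp\big(\pm\sum_{p>0}J_{(-p)}z^p/p\big)$. The boson–fermion correspondence gives the following identities in $\mathcal F$:
$$[J_\lambda X^\pm]=\pm nX^\pm,\qquad TX^\pm=\pm JX^\pm,$$
$$[X^\pm{}_\lambda X^\pm]=0,\qquad X^\pm(z)X^\mp=z^{-n}\mathcal E_\pm(z)1,$$
$$X^+(z)X^-_{(0)}\chi_j=z^{1-n}\mathcal E_+(z)\chi_j,\qquad X^-(z)X^+_{(0)}\bar\chi_j=z^{1-n}\mathcal E_-(z)\bar\chi_j .$$
Also $X^+$ commutes with each $\chi_j$, and $[X^+{}_\lambda\bar\chi_j]$ is, up to sign, the product of the $\chi_k$ with $k\ne j$. The conjugate statements hold for $X^-$.

Put $Y^\pm=SX^\pm=(-1)^{n+1}X^\pm_{(0)}G$. Transfer gives
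$$[G^\pm{}_\lambda X^\pm]=0,\qquad[G^\mp{}_\lambda X^\pm]=Y^\pm,\qquad[J_\lambda Y^\pm]=\pm(n-1)Y^\pm,$$
$$[X^\pm{}_\lambda Y^\pm]=0,\qquad X^\pm(z)Y^\mp=(-1)^{n+1}z^{1-n}\mathcal E_\pm(z)G^\pm .$$
By Proposition 7, the $X^\pm$ are $L$-primary of weight $n/2$. Up to the normalization of $X^\pm$ and $Y^\pm$, these are the brackets of Odake's algebra [O]. Its null relations are $TX^\pm=\pm JX^\pm$ and their images under $S$, and these hold as well.

**Remark 8.** Suppose $d\theta=0$. The paper [AAG] uses holomorphic coordinates in which the complex volume form is $\Psi=e^f dz_1\wedge\dots\wedge dz_n$, with $\theta=df$. These coordinates give odd sections $\eta^k,\eta_k$ (called $e^k,e_k$ there) with $[\eta^j{}_\lambda\eta_k]=2\delta_{jk}$. Write
$$\bar\chi_j=B_{jk}\eta_k/\sqrt2,\qquad\chi_j=(B^{-1})_{kj}\eta^k/\sqrt2 .$$
Since $\bar\Psi$ is constant on an $SU(n)$-frame, $e^f\det B$ is constant. Hence
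$$J=\tfrac12\eta^k\eta_k-\operatorname{tr}(B^{-1}TB)=\tfrac12\eta^k\eta_k+Tf=\tfrac12\eta^k\eta_k+S\psi(\theta).$$
So $\mathrm iJ$ is the current of [AAG, Theorem 1.1].

### 5.2 The case $Sp(n)$

On the span of the $\psi_i$, the positive modes of the $J^p$ vanish and $J^p_{(0)}J^q_{(0)}=\delta_{pq}+\mathrm i\varepsilon_{pqr}J^r_{(0)}$. Transfer gives $[G_\lambda J^q]=SJ^q=-J^q_{(0)}G$. We obtain
$$[J^p{}_\lambda J^q]=2\mathrm i\varepsilon_{pqr}J^r+2n\lambda\delta_{pq},\qquad[J^p{}_\lambda SJ^q]=-\delta_{pq}G+\mathrm i\varepsilon_{pqr}SJ^r .$$
Each $J^p$ is $L$-primary of weight one. These are the $N=4$ relations with $c=6n$.

### 5.3 The case $Spin(7)$

The vector $(\ell_{-1}^2-\frac34\ell_{-2})\psi_i$ is killed by $\ell_1$ and $\ell_2$. It therefore has norm zero and vanishes. Put $u=\ell_{-1}G$. Transfer gives
$$[\nu_\lambda G]=u+\tfrac1{16}\lambda G,\qquad[\nu_\lambda u]=\tfrac34\nu G+\tfrac{17}{16}\lambda u+\tfrac1{16}\lambda^2G .$$
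By (14), $\mathsf M:=SX=-8u+\frac12TG$. Substituting, and using $GX-XG=T\mathsf M-\frac14T^2G$, we find
$$\begin{gathered}[X_\lambda X]=\tfrac83\lambda^3+8(T+2\lambda)X,\qquad[L_\lambda X]=\tfrac13\lambda^3+(T+2\lambda)X,\\ [G_\lambda X]=\mathsf M+\tfrac12\lambda G,\\ [X_\lambda\mathsf M]=-\tfrac{15}4\lambda^2G+\lambda\big(8\mathsf M-\tfrac{15}4TG\big)+\tfrac{11}2T\mathsf M-\tfrac54T^2G-6GX .\end{gathered}$$
Together with their consequences under (17), these are the brackets of the Shatashvili–Vafa $Spin(7)$ algebra as listed in [RD, §2.2].

### 5.4 The case $G_2$

Put $\phi_r=\Phi_{(r+1/2)}$. By (8) and the primarity of $\Phi$,
$$\phi_r\phi_s+\phi_s\phi_r=-30\ell_{r+s}-\tfrac72(r^2-\tfrac14)\delta_{r+s,0},\qquad[\ell_p,\phi_r]=(\tfrac p2-r)\phi_{p+r}.$$
The following relations hold on each $\psi_i$, and hence on $v=G+\frac a7\Phi$:
$$\ell_{-1}^2=\tfrac45\ell_{-2},\qquad\ell_{-1}\phi_{-1/2}=\tfrac35\phi_{-3/2},\qquad\phi_{-3/2}\phi_{-1/2}=-10\ell_{-2}.\tag{19}$$
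For the first, the difference of the two sides applied to $\psi_i$ is killed by $\ell_1$ and $\ell_2$. For the second, it is killed by $\phi_{1/2}$ and $\phi_{3/2}$. Both differences therefore have norm zero and vanish. The third relation follows by applying $\phi_{-1/2}$ to the second and using the first.

Put $u=\ell_{-1}v$, $w=\phi_{-1/2}v$, $\mathsf K=S\Phi$ and $\mathsf M=SX$. Skew-symmetry gives
$$\mathsf K=w-\tfrac{6a}7X,\qquad\mathsf M=5u-\tfrac12Tv+\tfrac{5a}{14}T\Phi,\tag{20}$$
$$[G_\lambda\Phi]=\mathsf K+\tfrac a2\lambda^2,\qquad[G_\lambda X]=\mathsf M+\lambda\big(a\Phi-\tfrac12G\big).$$
The mode relations and (19) give
$$\begin{gathered}[\nu_\lambda v]=u+\tfrac1{10}\lambda v,\qquad[\nu_\lambda u]=\tfrac45\nu v+\tfrac{11}{10}\lambda u+\tfrac1{10}\lambda^2v,\\ [\nu_\lambda w]=\tfrac35\Phi v+\tfrac35\lambda w,\qquad[\Phi_\lambda w]=-15u-3\lambda v,\qquad\Phi w=2Xv .\end{gathered}\tag{21}$$
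Inside $\mathcal C$ we have
$$[X_\lambda X]=\tfrac{35}{24}\lambda^3-5(T+2\lambda)X,\qquad[\Phi_\lambda X]=-\tfrac52(T+3\lambda)\Phi .$$
Quasi-commutativity gives
$$\Phi\Phi=3TX,\qquad\Phi X-X\Phi=\tfrac54T^2\Phi,\qquad GX-XG=T\mathsf M+\tfrac14T^2G-\tfrac a2T^2\Phi .$$
Substituting (20) into (21) now yields
$$\begin{aligned}[\Phi_\lambda\mathsf K]&=-3\mathsf M+(3T+6\lambda)\big(a\Phi-\tfrac12G\big),\\ [X_\lambda\mathsf K]&=-3\Phi G-3\lambda\mathsf K+a(3T+6\lambda)X-\tfrac54a\lambda^3,\\ [X_\lambda\mathsf M]&=4XG+\tfrac{4a}7X\Phi+\big(\tfrac12T-5\lambda\big)\mathsf M+\tfrac14(T^2-9\lambda T-9\lambda^2)G\\&\quad-a\big(\tfrac{27}{14}T^2+3\lambda T+3\lambda^2\big)\Phi .\end{aligned}$$
The last identity in (21) becomes
$$4GX-2\Phi\mathsf K-4T\mathsf M-T^2G+a\big(\tfrac97T^2\Phi-\tfrac87\Phi X\big)=0.\tag{22}$$
These are the brackets and the defining null relation of $SV_a$ [DGG, §4.2]. The other brackets listed there follow from Proposition 7, equation (17) and quasi-commutativity.

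Only $[\mathsf M_\lambda\mathsf M]$ needs further rewriting to reach the form used in [DGG]. By (22),
$$X_{(0)}\mathsf M=6GX-\Phi\mathsf K-\tfrac{11}2T\mathsf M-\tfrac54T^2G .$$
Also $\Phi\,T\Phi=\frac25XX+\frac{27}{10}T^2X$ in $\mathcal C$. Indeed, the difference of the two sides is killed by $\ell_1$ and $\ell_2$, and a unitary Virasoro module of central charge $\frac7{10}$ has no nonzero primary vector of weight $4$ [FQS]. So (17) gives
$$\begin{aligned}[\mathsf M_\lambda\mathsf M]={}&-\tfrac{35}{24}\lambda^4+(\lambda^2+\lambda T)\big(10X-\tfrac92L-3a\mathsf K\big)+T^2\big(\tfrac{11}5X-\tfrac52L\big)\\&-6G\mathsf M+12LX+\tfrac25XX-\mathsf K\mathsf K .\end{aligned}$$
(The arXiv text of [DGG] omits a letter $M$ in $[X_\lambda M]$ and has misprints in the linear terms of $[M_\lambda M]$. The terms above are the ones forced by (17).)

## 6. The converse and the commuting sector

*Proof of "only if" in Theorem A(1).* Take any $K$-structure and any divergence, and form $G_\pm$ as in §3. Recall that $G_-=-\psi_\alpha\hat c_\alpha$ up to terms commuting with $\mathcal F$. Suppose the stated relations hold with some NS vector $G$.

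*The case $SU(n)$.* The relations (18) imply $J_{(0)}^2SJ=SJ$. Since $J_{(0)}$ preserves the bidegree, both $S_+J$ and $S_-J$ have only the $J_{(0)}$-charges $\pm1$. By skew-symmetry,
$$S_\pm J=-J_{(0)}G_\pm+TJ_{(1)}G_\pm .$$
In particular,
$$S_-J=\psi_\alpha\,J_{(0)}\hat c_\alpha-T(\psi_\alpha\,J_{(1)}\hat c_\alpha).$$
The first term has charges $\pm2$ and the second has charge $0$, so both vanish. Using Lemma 1(b) for the second term, we find that each $\hat c_\alpha$ commutes with $J$. This means $c_\alpha\in\mathfrak{su}(n)_{\mathbb C}$, which is (K1).

The components of $S_+J$ of charge $\pm3$ are nonzero multiples of the corresponding components of $c_{ijk}\psi_i\psi_j\psi_k$. So the three-form $c_{ijk}$ has no $(3,0)$ part. By (K1), neither does $\mathfrak S\Gamma^+$. Equation (10) gives $H^{3,0}=0$, which is (K2).

*The case $Sp(n)$.* Every real unit combination of $J^1,J^2,J^3$ satisfies the $N=2$ relations. Apply the previous case to each of them. The corresponding copies of $\mathfrak{su}(2n)$ intersect in $\mathfrak{sp}(n)$, so (K1) and (K2) hold.

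*The cases $G_2$ and $Spin(7)$.* The brackets $[X_\lambda\mathsf M]$ and $[G_\lambda X]$ show that $\ell_1S\nu$ is a sum of $\ell_0$-eigenvectors with eigenvalues in $\{h,\frac32\}$. The same then holds for its component of bidegree $(0,1)$. Computing as in (14) and (15), that component is
$$\ell_1S_-\nu=-2\psi_\alpha\,\ell_0(\ell_0-1)\hat c_\alpha .$$
On $\mathcal F_1=\mathfrak k_{\mathbb C}\oplus\mathfrak k_{\mathbb C}^\perp$, the operator $\ell_0$ kills the first summand. The second summand consists of affine primaries in the seven-dimensional representation. So $\ell_0$ acts on it by $\frac35$ for $G_2$ and by $\frac12$ for $Spin(7)$. Neither value lies in $\{0,1,h,\frac32\}$. Hence $c_\alpha\in\mathfrak k_{\mathbb C}$, which is (K1). ∎

*Proof of Theorem A(2).* If the Lee form is closed, then locally $\theta=df$, and (11) is the divergence of the density $e^{-f}\mathrm{vol}_g$. So it is compatible. By Theorem B(2), $G_-$ is an NS vector commuting with $G_+$. By Proposition 6 it commutes with $\mathcal C$. The algebra of §5 lies in the subalgebra generated by $G_+$ and $\mathcal C$. ∎

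*Proof of Corollary C.* Take $E=TM\oplus T^*M$ with $H=0$ and the Riemannian divergence. The generalized Ricci and scalar curvatures of $V_\pm$ are then constant multiples of the ordinary ones [ŠV, §§3–4]. Theorem B gives the first claim.

Now suppose the holonomy lies in $K$. Use the frame $e_\alpha=\mathrm i(E_\alpha-gE_\alpha)/\sqrt2$ of $V_-$, where $E_\alpha$ is a $K$-frame with Levi-Civita coefficients $\Gamma$. Then
$$c_{i\alpha\beta}=\tfrac1{\sqrt2}\Gamma_{i\alpha\beta},\qquad c_{\alpha\beta\gamma}=\tfrac{\mathrm i}{\sqrt2}\mathfrak S\Gamma_{\alpha\beta\gamma},\qquad d_\beta=\tfrac{\mathrm i}{\sqrt2}\Gamma_{\alpha\beta\alpha}.$$
So (12) holds with $\mu=0$ for $V_-$ as well as for $V_+$. Sections 4 and 5 give two realizations, built from $G_\pm$ and two copies $\mathcal C_\pm$ of the coset.

The two cosets commute because the $\psi_i$ commute with the $\psi_\alpha$. By Proposition 6, $G_\mp$ commutes with $\mathcal C_\pm$. By Theorem B, $G_+$ commutes with $G_-$. ∎
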